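\documentclass[12pt]{article}
\usepackage{amssymb}
\usepackage{amsmath}
\usepackage{theorem}

\newcommand{\bC}{{\mathbb C}}
\newcommand{\bP}{{\mathbb P}}
\newcommand{\bQ}{{\mathbb Q}}
\newcommand{\bR}{{\mathbb R}}
\newcommand{\bZ}{{\mathbb Z}}
\newcommand{\cD}{{\mathcal D}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cX}{{\mathcal X}}
\newcommand{\oK}{\overline{K}}
\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\ra}{\rightarrow}

{\theorembodyfont{\rm}
\newtheorem{dfn}{Definition}[section]
\newtheorem{exam}[dfn]{Example}
\newtheorem{rem}[dfn]{Remark}
\newtheorem{prob}[dfn]{Problem}
}
\newtheorem{conj}[dfn]{Conjecture}
\newtheorem{theo}[dfn]{Theorem}
\newtheorem{prop}[dfn]{Proposition}
\newtheorem{coro}[dfn]{Corollary}

\title{\Large Density of Campana points on ruled orbifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

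\section{Introduction}

Let $X$ be a smooth projective variety over a number field $K$ and
$$\Delta=\sum_\alpha \Bigl(1-\frac{1}{m_\alpha}\Bigr)D_\alpha$$
a divisor with prime components $D_\alpha$ and finite integer weights
$m_\alpha\ge 2$. A rational point is a Campana point of the orbifold
$(X,\Delta)$ if, at every place outside a fixed finite set, it either
misses $D_\alpha$ or meets it with multiplicity at least $m_\alpha$.
Over $\bQ$, these are the points at which given polynomials take
$m$-full values. Campana conjectured that such points are potentially
dense whenever the orbifold is special, for instance when it is Fano or
Calabi--Yau. One may ask, more ambitiously, for weak approximation.

The standard way to produce Campana points is to push forward rational
points from a cover with ramification $m_\alpha$ along $D_\alpha$
(see \cite{DG}, \cite{Beukers}). Finitely many covers give only a thin
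set, so approximation needs something more. It was first studied by
Nakahara and Streeter \cite{NS}, and for toric varieties by Moerman
\cite{Moerman}. On the projective line the special orbifolds are those
with $\deg\Delta\le 2$. Wei \cite{Wei} has recently proved weak
approximation when $\deg\Delta<2$, and also for $\bP^n$ with $n+3$
hyperplanes or two quadrics of weight two. All these orbifolds are Fano.
When $\deg\Delta=2$ the covers have genus one and do not satisfy weak
approximation themselves. To our knowledge, it was not known in this case
that local solubility implies the existence of even one Campana point.

We prove weak approximation for every special orbifold structure on
$\bP^1$, over every number field (Theorem \ref{theo:line}). As no rank
hypothesis is needed, the result can be applied to all the fibers of a
ruling at once. This gives:
\begin{itemize}
\item weak approximation, after a finite extension of $K$, for every Fano
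or Calabi--Yau orbifold structure on a smooth rational surface other than
$\bP^2$ (Theorem \ref{theo:nef});
\item Campana's conjecture for every special orbifold surface ruled by
special orbifold curves (Theorem \ref{theo:special}); this includes those
of Kodaira dimension one whose boundary meets the general fiber of the
Iitaka fibration;
\item weak approximation for every Fano or Calabi--Yau orbifold structure
on $(\bP^1)^n$, and a Hasse principle for squareful values of quartic forms
and cubeful values of cubic forms (Corollaries \ref{coro:spaces} and
\ref{coro:forms}).
\end{itemize}

We start from a rational point of $\bP^1$ and lift it to a twist of the
genus one cover. The places where the point fails the Campana condition
are places of additive reduction for the twist. Multiplication by the
residue characteristic moves the lift towards a ramification point and
repairs the failure. Divisibility along the multiples of a point has been
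used on particular elliptic curves by Nitaj \cite{Nitaj}, Cohn \cite{Cohn}
and Bajpai--Bennett--Chan \cite{BBC}, to answer questions of Erd\H{o}s on
powerful numbers. Here the twist varies, and the multiple has to return
to a prescribed neighborhood. The main difficulty is at the archimedean
places, where we do not know the closure of the group generated by a
given point. We get around it by varying the point, using D\"orge's
method for Hilbert's irreducibility theorem \cite{Dorge}.

Section \ref{sect:gen} contains the definitions and the conjecture.
In Section \ref{sect:geom} we collect what we need about covers of the
line and sections of rulings. Section \ref{sect:line} treats the
projective line, and Section \ref{sect:fib} passes from the line to
fibrations. The last section is devoted to surfaces and ends with the
cases that remain open.

\section{Generalities}
\label{sect:gen}

\subsection{Campana points}

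An {\em orbifold} is a pair $(X,\Delta)$ as above, with $X$ geometrically
integral. We put $D=\sum D_\alpha$ and assign weight one to all other prime
divisors. We do not require $D$ to have normal crossings unless we say so.
The orbifold is {\em Fano} if $-(K_X+\Delta)$ is ample and
{\em Calabi--Yau} if $K_X+\Delta$ is numerically trivial.

Finite sets of places always contain the archimedean places. A finite
place $v$ is normalized by $v(K_v^*)=\bZ$, and we fix an extension of it
to $\oK$. A {\em model} over $\cO_S$ consists of a flat proper model $\cX$
of $X$ and the closures $\cD_\alpha$ of the $D_\alpha$. For $v\notin S$, a
point $P\in (X\setminus D)(K_v)$ extends to an $\cO_v$-point of $\cX$. The
ideal of $\cD_\alpha$ pulls back to an ideal of $\cO_v$, whose valuation
we denote by $n_v(D_\alpha,P)$. We say that $P$ is {\em Campana at $v$} if
$$n_v(D_\alpha,P)=0\quad\text{or}\quad n_v(D_\alpha,P)\ge m_\alpha
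\qquad\text{for all }\alpha .$$
Such points form an open subset $X_\Delta(\cO_v)\subset X(K_v)$.
A {\em Campana point} is a $K$-point which is Campana at all $v\notin S$
(see \cite{Abramovich}, \cite{PSTV}; we exclude the points of $D$).
For a closed subset $Z\subset X$, we say that $P$ {\em avoids $Z$ at $v$}
if its reduction is not in the closure of $Z$. This is also an open
condition.

{\em Weak approximation} means that the Campana points are dense in
$$\prod_{v\in S}X(K_v)\times\prod_{v\notin S}X_\Delta(\cO_v).$$
It contains the Hasse principle. It also implies that the set of Campana
points is either empty or not thin \cite{NS}. A stronger property is
better suited to induction.

\begin{dfn}\label{dfn:pure}
An orbifold has {\em pure approximation} if for each closed $Z\subset X$
of codimension $\ge 2$ there is a finite set $S_0\supset S$ with the
following property. Given a finite set $T\supset S_0$ and nonempty open
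sets $U_v\subset X(K_v)$ for $v\in T$, some $P\in X(K)$ lies in every
$U_v$, and is Campana and avoids $Z$ at every $v\notin T$.
\end{dfn}

Two models agree at almost all places, so this does not depend on $S$ or
on the model. It implies weak approximation for every $S$ and every model.
Indeed, we may assume that no $X_\Delta(\cO_v)$ is empty. We enlarge the
set of places at which we wish to approximate so that it contains $S_0$,
and take $U_v=X_\Delta(\cO_v)$ at the added places outside $S$.

\subsection{Campana's conjecture}

Campana points are {\em potentially dense} if they become Zariski dense
over a finite extension of $K$, for a suitable $S$.

Let $f:X\ra B$ be a fibration over a smooth curve. For $b\in B(\oK)$ write
$f^*b=\sum a_\Gamma\Gamma$, and let $m_\Gamma$ be the weight of $\Gamma$.
The {\em orbifold base} of $f$ is given by
\begin{equation}\label{eqn:base}
m_b=\min_\Gamma a_\Gamma m_\Gamma,\qquad
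\Delta_B=\sum_b\Bigl(1-\frac1{m_b}\Bigr)b .
\end{equation}
An orbifold with simple normal crossings boundary is {\em special} if it
has no fibration whose orbifold base is positive-dimensional and of general
type (see \cite{Campana2}). We only use that, for a special orbifold, every
fibration over a curve has $\deg(K_B+\Delta_B)\le 0$.

\begin{conj}[Campana \cite{Campana1}, \cite{Campana2}]\label{conj:campana}
Campana points on a special orbifold are potentially dense.
\end{conj}

\begin{prob}[Approximation on special orbifolds]\label{prob:wa}
Suppose that $(X,\Delta)$ is special and $X$ is rational over $K$.
Do the Campana points satisfy weak approximation? Are they at least not
thin, for $S$ large?
\end{prob}

For Fano orbifold structures on projective spaces, questions of this kind
are raised in \cite{PSTV} and \cite{NS}.

\section{Geometry}
\label{sect:geom}

\subsection{Covers of the line}
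\label{sect:covers}

Let $(\bP^1,\Delta)$ be an orbifold with $\deg\Delta\le 2$. Let
$x_1,\ldots,x_r$ be the geometric points of $D$ and $m_1,\ldots,m_r$ their
weights. We choose a coordinate $t$ over $K$ with all $x_i\ne\infty$, and
put $q(t)=\prod(t-x_i)\in K[t]$.

If $r\le 2$, we may add rational points to $D$ and replace the weights by a
common multiple, so that $r=2$ and $m_1=m_2$. Assume this has been done.
Then there is a Galois cover
$$\pi:Y\ra\bP^1$$
over $\oK$ with ramification index $m_i$ above $x_i$ and no other
ramification. If $\deg\Delta<2$, then $Y$ has genus zero and $\pi$ is the
quotient by one of Klein's finite groups. This cover is unique up to
isomorphism, since it is the universal orbifold cover.

If $\deg\Delta=2$, the weights are
$$(2,2,2,2),\quad (3,3,3),\quad (2,4,4)\quad\text{or}\quad (2,3,6).$$
Let $m$ be the largest weight. We take for $Y$ the smooth projective model
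of
$$w^m=F(t),\qquad F(t)=\prod_i(t-x_i)^{m/m_i}\in K[t].$$
It is defined over $K$ and has genus one. Its regular differentials are the
multiples of
\begin{equation}\label{eqn:diff}
\frac{w\,dt}{q(t)}=\prod_i(t-x_i)^{1/m_i-1}\,dt .
\end{equation}

\subsection{Latt\`es maps}

Suppose that $\deg\Delta=2$, and let $J$ be the Jacobian of $Y$. Take a
totally ramified point $o\in Y(\oK)$ as origin. Then $\mu_m$ acts on $Y$ by
group automorphisms. Each ramification point is fixed by an element of
order two or three, and is therefore killed by $6$. Since $\Gal(\oK/K)$
permutes the ramification points, the morphism
$$\tau:Y\ra J,\qquad \tau(y)=6(y-o),$$
is defined over $K$. Hence so is
\begin{equation}\label{eqn:mult}
y\mapsto Ny=y+j\tau(y),\qquad N=1+6j,\quad j\in\bZ .
\end{equation}
This is the usual way of moving points on a genus one curve with no
rational origin (compare \cite{BT} and \cite[\S 4]{HT}).

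The map (\ref{eqn:mult}) fixes every ramification point and commutes with
$\mu_m$. It therefore descends to a Latt\`es map
$$\varphi_N:\bP^1\ra\bP^1,\qquad \varphi_N(\pi(y))=\pi(Ny),$$
defined over $K$. The construction applies equally to the twists
$w^m=cF(t)$, $c\in K^*$. These are isomorphic over $\oK$ as covers, so they
all give the same maps $\varphi_N$.

\subsection{Sections of rulings}
\label{sect:sections}

By a {\em ruling} we mean a morphism $f:X\ra B$ of smooth projective
varieties whose generic fiber is isomorphic to $\bP^1_{K(B)}$. We write
$\deg_f\Delta$ for the degree of $\Delta$ on this fiber. A prime divisor
of $X$ is horizontal if it dominates $B$, and vertical otherwise.

Let $\sigma$ be a rational section of $f$ and $H\subset B$ a prime divisor,
with generic point $\eta_H$. Then $\sigma$ is defined at $\eta_H$. As $X$
is regular, $f$ is smooth at $\sigma(\eta_H)$. Thus $\sigma(\eta_H)$ lies
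on a unique vertical prime divisor $\Gamma_H$, which has multiplicity one
in $f^*H$. Let $m_H$ be the weight of $\Gamma_H$, and put
$$\Delta_\sigma=\sum_H\Bigl(1-\frac1{m_H}\Bigr)H .$$
This is the pullback by $\sigma$ of the vertical part of $\Delta$.

\begin{prop}\label{prop:move}
Let $\cH$ be a finite set of prime divisors of $B$, and $E\subset X$ a
proper closed subset containing no $\Gamma_H$ with $H\in\cH$. There is a
rational section $\sigma'$, not contained in $E$, such that
$\sigma'(\eta_H)\in\Gamma_H\setminus E$ for all $H\in\cH$.
\end{prop}

{\em Proof.}
The fiber of $\Gamma_H$ over $\eta_H$ is a component of a regular
degeneration of $\bP^1$, so it has genus zero. It has the smooth rational
point $\sigma(\eta_H)$, and hence infinitely many rational points. Choose
one outside $E$ at which $f$ is smooth. By Hensel's lemma, the points of the
generic fiber over the completion of $K(B)$ along $H$ which have this
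reduction form a nonempty open set. Now apply weak approximation for
$\bP^1$ over $K(B)$ at the valuations in $\cH$.
\hfill $\square$

\section{Approximation on the line}
\label{sect:line}

For $P\in\bP^1(K_v)$ put $(P\cdot x_i)_v=\max(0,v(P-x_i))$, with the value
zero at $P=\infty$.

\begin{theo}\label{theo:line}
Let $(\bP^1,\Delta)$ be an orbifold over $K$ with $\deg\Delta\le 2$. There
is a finite set of places $S_0$ with the following property. Let
$T\supset S_0$ be finite, let $U_v\subset\bP^1(K_v)$ be a nonempty open set
for each $v\in T$, and let $R\ge 1$ be an integer. Then there is a $K$-point
$P'\notin D$, lying in every $U_v$, such that
$$m_i\mid (P'\cdot x_i)_v\quad\text{or}\quad (P'\cdot x_i)_v\ge R$$
for all $i$ and all $v\notin T$. In particular, $(\bP^1,\Delta)$ has pure
approximation, and so satisfies weak approximation.
\end{theo}

The last assertion follows from the first with $R=\max m_i$. The
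modification made in Section \ref{sect:covers} for $r\le 2$ only strengthens
the conclusion, so we may use the cover $\pi$. We shrink the $U_v$ so that
they contain neither $\infty$ nor any $x_i$.

\subsection{Reduction of the cover}

Choose a finite Galois extension $L/K$ over which $\pi$, its automorphisms
and its ramification points are defined. If $\deg\Delta<2$, the uniqueness
of $\pi$ allows us to assume also that $L(Y)$ is Galois over $K(t)$. Let
$S_0$ contain the places above $2$ and $3$, and be so large that outside
$S_0$:
\begin{itemize}
\item $L/K$ is unramified, and the $x_i$ are integral with distinct
reductions;
\item $\pi$ extends to a finite morphism from a smooth proper model of $Y$;
\item the ramification points $\rho$ give disjoint sections of this model,
$\pi$ is \'etale away from them, and
$\pi^*x_i=m_i\sum_{\pi(\rho)=x_i}\rho$;
\item if $\deg\Delta<2$, the group $\Gal(L(Y)/K(t))$ acts on the model.
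\end{itemize}
For $v\notin S_0$ and $y\in Y(\oK_v)$ we then have
\begin{equation}\label{eqn:ram}
(\pi(y)\cdot x_i)_v=m_i\sum_{\pi(\rho)=x_i}(y\cdot\rho)_v ,
\end{equation}
where $(y\cdot\rho)_v$ is the valuation at $y$ of a local equation of the
section $\rho$. If $y$ is defined over an unramified extension of $K_v$,
the left side is divisible by $m_i$.

Let $P$ be a $K$-point outside $D$. We call $v\notin S_0$ {\em bad} for $P$
if $P$ is congruent to some $x_i$ modulo $v$, and {\em good} otherwise.
There are finitely many bad places. At a good place $\pi$ is \'etale above
the reduction of $P$, so the points of $\pi^{-1}(P)$ are unramified.

\subsection{The Fano case}

For $\deg\Delta<2$, weak approximation is due to Wei \cite{Wei}. We include
a short proof of the form stated above.

Choose a $K$-point $P$ in all the $U_v$, and $y\in Y(\oK)$ above it. Every
element of $\Gal(\oK/K)$ has a unique lift to $\Gal(\oK(Y)/K(t))$ which
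fixes $y$. These lifts descend $\pi$ to a cover $Y_P\ra\bP^1$ over $K$ on
which $y$ is rational. Thus $Y_P\simeq\bP^1_K$.

Let $v\notin T$ be good for $P$. The usual action of the inertia group
fixes $y$, so it agrees with the lifted action. Every point of $Y_P(K_v)$
is therefore an unramified point of $Y$. By (\ref{eqn:ram}), its image meets
$x_i$ with multiplicity divisible by $m_i$.

Let $v\notin T$ be bad for $P$. Then $y$ is congruent to exactly one
ramification point $\rho_v$. The lifted decomposition group preserves
congruences and fixes $y$, so it fixes $\rho_v$. Hence
$\rho_v\in Y_P(K_v)$.

By weak approximation on $Y_P$, there is a $K$-point close to $y$ at all
$v\in T$ and close to $\rho_v$ at all bad $v\notin T$. Its image is the
required point $P'$.
\hfill $\square$

\subsection{The Calabi--Yau case: finite places}

From now on $\deg\Delta=2$. We look for $P'$ in the form $\varphi_N(P)$.

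\begin{prop}\label{prop:repair}
Let $P\in\bP^1(K)$ and $N\equiv 1\pmod 6$ satisfy $\varphi_N(P)\notin D$.
Let $v\notin S_0$ have residue characteristic $p$.

a) If $v$ is good for $P$, then $m_i$ divides $(\varphi_N(P)\cdot x_i)_v$
for all $i$.

b) If $v$ is bad for $P$ and $p^{6R}\mid N$, then each
$(\varphi_N(P)\cdot x_i)_v$ is zero or at least $R$.
\end{prop}

{\em Proof.}
Let $y\in Y(\oK_v)$ lie above $P$. In case a) the point $y$ is unramified.
So is $Ny$, and (\ref{eqn:ram}) applies.

In case b) we have $y=\rho+z$, where $\rho$ is a ramification point above
some $x_i$ and $z$ lies in the formal group. Put $\lambda(z)=(z\cdot o)_v$.
The number $(P\cdot x_i)_v$ is a positive integer, because $L/K$ is
unramified at $v$. So $\lambda(z)\ge 1/m_i\ge 1/6$. In a formal parameter
$u$, multiplication by $p$ is $pu$ plus integral terms of higher order.
Therefore
$$\lambda(pz)\ge\min(\lambda(z)+1,\,2\lambda(z))\ge\lambda(z)+1/6 .$$
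Multiplication by any other integer does not decrease $\lambda$, so
$\lambda(Nz)\ge R$. Since $Ny=\rho+Nz$, the claim follows from
(\ref{eqn:ram}).
\hfill $\square$

\

We turn to the places of $T$. Choose $P_0\in K$ in all the $U_v$. Let $Y_0$
be the twist $w^m=F(t)/F(P_0)$ and $J_0$ its Jacobian. We keep the letters
$\pi$ and $\tau$ for the maps on $Y_0$. The map $\pi$ is \'etale at the
rational point $(P_0,1)$. So for each $v\in T$ we can find an open
neighborhood $V_v$ of $P_0$ in $K_v$, an analytic section
$\xi_v:V_v\ra Y_0(K_v)$ of $\pi$, and an open neighborhood $W_v$ of zero in
$J_0(K_v)$, such that
$$\pi(\xi_v(V_v)+W_v)\subset U_v .$$
For finite $v$ we take $W_v$ to be a subgroup. Let $M$ be a positive
multiple of $6$ which is divisible, for each finite $v\in T$, by the index
of $W_v$ and by the residue characteristic.

The product of identity components
$$A=\prod_{v\mid\infty}J_0(K_v)^\circ$$
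is a compact real torus. Put $W=A\cap\prod_{v\mid\infty}W_v$. As $M$ is
even, we have a real analytic map
$$a:\prod_{v\mid\infty}V_v\ra A,\qquad
a((P_v))=\bigl(M\tau(\xi_v(P_v))\bigr).$$
Formula (\ref{eqn:mult}) now gives the following.

\begin{prop}\label{prop:return}
Suppose that $P\in K$ lies in $V_v$ for all $v\in T$, and that $\ell\in\bZ$
satisfies $\ell\, a(P)\in W$. Then $\varphi_{1+6M\ell}(P)\in U_v$ for all
$v\in T$.
\end{prop}

\subsection{The Calabi--Yau case: archimedean places}

Proposition \ref{prop:repair} forces $\ell$ into a nonzero residue class,
whose modulus depends on $P$. We must choose $P$ so that this class still
contains an $\ell$ with $\ell\, a(P)\in W$.

\begin{prop}\label{prop:arch}
There are a point $P\in K$ and a nonzero integer $G$ such that

a) $P\in V_v$ for all $v\in T$;

b) if $v\notin T$ is bad for $P$, then its residue characteristic $p$
satisfies $p\nmid M$ and $p^{6R}\mid G$;

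c) every coset in $A$ of the cyclic group generated by $G\,a(P)$ meets $W$.
\end{prop}

{\em Proof.}
We first reduce c) to finitely many conditions. Take a continuous function
$\psi\ge 0$ on $A$, supported in $W$, with mean one. Approximate it
uniformly within $1/3$ by a trigonometric polynomial, and let $\Xi$ be the
finite set of nontrivial characters $A\ra\bR/\bZ$ occurring there. Let $A'$
be a closed subgroup on which no $\chi\in\Xi$ vanishes identically. The
mean of the polynomial over any coset of $A'$ is its constant term. So the
mean of $\psi$ over the coset is at least $1/3$, and the coset meets $W$.
Since $W$ is open, c) holds provided that
\begin{equation}\label{eqn:char}
\chi(G\,a(P))\ne 0\qquad\text{for all }\chi\in\Xi .
\end{equation}

Next we construct a sequence of candidates. Choose $Q\in K$ which lies in
$V_v$ for $v\in T$, and which is integral and not congruent to any $x_i$ at
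the places $v\notin T$ dividing $M$. This is possible because $r\le 4$ and
these places have at least five residue classes. For an embedding
$\iota:K\ra\bC$, let $x_{\iota,i}$ be the images of the $x_i$ under an
extension of $\iota$ to $\oK$. Choose $\omega\in K^*$ such that the numbers
$$s_{\iota,i}=\frac{x_{\iota,i}-\iota(Q)}{\iota(\omega)}$$
are pairwise distinct. They are nonzero, and by the linear independence of
embeddings we only have to avoid finitely many proper $\bQ$-subspaces of
$K$. Multiplying $\omega$ by a large power of $M$, we make it small at all
places dividing $M$. Then for all large $n\equiv 1\pmod M$ the point
$$P_n=Q+\omega/n$$
satisfies a), and every $v\notin T$ dividing $M$ is good for $P_n$.

Choose an integer $c\ge 1$ such that the polynomial $cn^rq(Q+\omega/n)$ in
$n$ has integral coefficients, and put
$$G(n)=\mathrm{N}_{K/\bQ}\bigl(cn^rq(P_n)\bigr)^{6R}.$$
This is a nonzero polynomial in $\bZ[n]$, since $q(Q)\ne 0$. If $v\notin T$
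is bad for $P_n$, then $v(q(P_n))>0$. So the pair $(P_n,G(n))$ satisfies b)
as well.

Suppose that (\ref{eqn:char}) fails for all these pairs. Then for one
$\chi\in\Xi$ we have $\chi(G(n)a(P_n))=0$ on a set $I$ of integers of
positive upper density. For real $s$ near zero, let $h(s)$ be a real analytic
lift of $\chi(a(Q+s\omega))$. The function
$$g(x)=G(x)h(1/x)$$
takes integer values on $I$. For large $x$ it is the sum of a polynomial of
degree at most $d=\deg G$ and a convergent series $\sum_{k\ge 1}c_kx^{-k}$.

We argue as in \cite{Dorge}. By the pigeonhole principle, $I$ contains
infinitely many translates of a fixed set of $d+2$ integers. The divided
differences of $g$ on these translates are rational numbers with a common
denominator. By the mean value theorem they have the form
$g^{(d+1)}(x)/(d+1)!$ with $x\ra\infty$. They tend to zero, so they
eventually vanish. But if some $c_k\ne 0$, then $g^{(d+1)}(x)\ne 0$ for all
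large $x$. Hence $g$ is a polynomial, and $h$ is a rational function.

On the other hand, let $\theta$ be a nonzero invariant differential on
$J_0$, defined over $K$. The differential of $\chi$ is a nontrivial linear
combination of the forms $\iota(\theta)$, as $\iota$ runs over all the
embeddings of $K$. The pullback $\tau^*\theta$ is a nonzero multiple of
(\ref{eqn:diff}). It follows that, for suitable branches,
$$h'(s)=\sum_\iota\beta_\iota\prod_i(s-s_{\iota,i})^{1/m_i-1},$$
with complex constants $\beta_\iota$, not all zero. Take $\iota$ with
$\beta_\iota\ne 0$. Continue this identity analytically towards
$s_{\iota,1}$, along a path avoiding the other singular points. All the
other summands stay bounded. So $|h'(s)|$ grows like
$|s-s_{\iota,1}|^{1/m_1-1}$, with an exponent strictly between $-1$ and $0$.
This is impossible for a rational function.
\hfill $\square$

\

{\em End of the proof of Theorem \ref{theo:line}.}
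Take $P$ and $G$ from Proposition \ref{prop:arch}. Let $G_0$ be the largest
divisor of $G$ prime to $M$. As $6\mid M$, there is an $\ell_0$ with
$1+6M\ell_0\equiv 0\pmod{G_0}$. By c), some $\ell\equiv\ell_0\pmod G$
satisfies $\ell\, a(P)\in W$. Put
$$N=1+6M\ell,\qquad P'=\varphi_N(P).$$
By Proposition \ref{prop:return}, $P'$ lies in every $U_v$, and in
particular $P'\notin D$. By b), we have $p^{6R}\mid N$ at every bad place
$v\notin T$. Proposition \ref{prop:repair} gives the required
multiplicities at all $v\notin T$.
\hfill $\square$

\section{The fibration method}
\label{sect:fib}

We shall use Theorem \ref{theo:line} in the following form.

\begin{prop}\label{prop:curve}
Let $(X,\Delta)$ be an orbifold with a model over $\cO_T$, and
$Z\subset X$ a closed subset. Let $C\simeq\bP^1_K$ be a curve in
$X\setminus Z$, not contained in $D$, with $D|_C$ reduced and
$\Delta\cdot C\le 2$. Assume that for each $v\notin T$ some point of
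$C(K_v)$ is Campana and avoids $Z$ at $v$. Then the points of $C(K)$ which
are Campana and avoid $Z$ at every $v\notin T$ are dense in
$\prod_{v\in T}C(K_v)$.
\end{prop}

{\em Proof.}
Let the $x_i$ be the geometric points of $C\cap D$. Outside a finite set
$T'\supset T$, the closures of $C$ and $Z$ are disjoint, and
$n_v(D_\alpha,P)$ is the sum of the $(P\cdot x_i)_v$ over $x_i\in D_\alpha$
for $P\in C(K_v)$. Enlarge $T'$ to contain the set $S_0$ of
$(C,\Delta|_C)$. At each $v\in T'\setminus T$, the hypothesis provides a
nonempty open set of suitable local points. Apply Theorem \ref{theo:line}
with these open sets and $R=\max m_\alpha$.
\hfill $\square$

\begin{theo}\label{theo:fib}
Let $(X,\Delta)$ be an orbifold, $f:X\ra B$ a ruling with
$\deg_f\Delta\le 2$, and $\sigma$ a rational section. If
$(B,\Delta_\sigma)$ has pure approximation, then so does $(X,\Delta)$.
\end{theo}

{\em Proof.}
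Let $Z\subset X$ be closed of codimension $\ge 2$. Let $E$ be the union of
$Z$ and the horizontal components of $D$. It contains no vertical prime
divisor. Let $\cH$ be the set of prime divisors of $B$ which are images of
components of $D$. Proposition \ref{prop:move}, applied to $\cH$ and $E$,
gives a rational section $\sigma_1$. We apply it again, after adding to
$\cH$ the divisorial components of the closure of $\sigma_1^{-1}(E)$, and
obtain $\sigma_2$. There is then a closed subset $Z_B\subset B$ of
codimension $\ge 2$ such that on $B\setminus Z_B$:
\begin{itemize}
\item both sections are defined, and $\sigma_1^{-1}(E)$ and
$\sigma_2^{-1}(E)$ are disjoint;
\item for vertical $D_\alpha$ and $j=1,2$, the divisor $\sigma_j^*D_\alpha$
equals $H$ if $D_\alpha=\Gamma_H$, and is zero if $D_\alpha$ is not of this
form.
\end{itemize}
These properties extend to the models outside a finite set $S_0$. Suppose
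that $v\notin S_0$, and that $b\in B(K_v)$ is Campana for $\Delta_\sigma$
and avoids $Z_B$ at $v$. Then one of the points $\sigma_j(b)$ avoids $E$ at
$v$, and it has the required multiplicities along the vertical components
of $D$. So it is Campana for $\Delta$ and avoids $Z$ at $v$.

Enlarge $S_0$ so that Definition \ref{dfn:pure} applies to
$(B,\Delta_\sigma)$ and $Z_B$. Let $T\supset S_0$ and open sets
$U_v\subset X(K_v)$ be given. There is a dense open $B^\circ\subset B$ over
which $f$ is a trivial $\bP^1$-bundle whose fibers miss $Z$ and meet $D$
transversally. For $v\in T$, the set $f(U_v)\cap B^\circ(K_v)$ is open and
nonempty. Choose $b\in B(K)$ in all these sets, which is Campana and avoids
$Z_B$ outside $T$. The fiber $C=f^{-1}(b)$ meets every $U_v$. By the previous
paragraph it satisfies the hypotheses of Proposition \ref{prop:curve},
which supplies the required point.
\hfill $\square$

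\begin{coro}\label{coro:spaces}
The following orbifolds have pure approximation over any number field:

a) $((\bP^1)^n,\Delta)$, if $-(K_{(\bP^1)^n}+\Delta)$ is nef;

b) $(\bP^n,\Delta)$, if $\deg\Delta\le 2$.
\end{coro}

{\em Proof.}
We use induction on $n$, starting from Theorem \ref{theo:line}. In a), the
hypothesis says that $\Delta$ has degree at most two in each factor. Forget
one factor and take a constant section $\sigma$. Then $\Delta_\sigma$
satisfies the same hypothesis, and Theorem \ref{theo:fib} applies.

In b), given $Z$, blow up a rational point outside $Z\cup D$. Projection
from this point is a ruling over $\bP^{n-1}$ for which all the $D_\alpha$
are horizontal. So $\Delta_\sigma=0$, and Theorem \ref{theo:fib} applies
again. The points obtained on the blowup map to the required points of
$\bP^n$.
\hfill $\square$

\

Recall that a nonzero integer is $m$-full if each of its prime factors
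occurs with exponent at least $m$.

\begin{coro}\label{coro:forms}
Let $\Phi\in\bZ[z_0,\ldots,z_n]$, $n\ge 1$, be a form with no repeated
factor over $\bQ$. Suppose that $\Phi$ is quartic and $m=2$, or that $\Phi$
is cubic and $m=3$. Assume that for every prime $p$ there is a primitive
$z\in\bZ_p^{n+1}$ such that $\Phi(z)$ is a unit or is divisible by $p^m$.
Then the primitive integer vectors at which $\Phi$ is $m$-full are dense in
$\bP^n(\bR)$.
\end{coro}

{\em Proof.}
Give weight $m$ to every component of $\Phi=0$. Then $\deg\Delta=2$. Apply
Corollary \ref{coro:spaces} b), including in $T$ the primes dividing the
content of $\Phi$. At the primes of $T$, use the open sets provided by the
hypothesis.
\hfill $\square$

\section{Orbifold surfaces}
\label{sect:surf}

\subsection{Weak approximation}

\begin{theo}\label{theo:nef}
Let $(X,\Delta)$ be an orbifold surface with $-(K_X+\Delta)$ nef. If $X$ has
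a ruling over $\bP^1$ defined over $K$, then $(X,\Delta)$ has pure
approximation. In particular, this holds over a finite extension of $K$
whenever $X_{\oK}$ is rational and not isomorphic to $\bP^2$.
\end{theo}

{\em Proof.}
Let $f$ be the ruling. Intersecting $K_X+\Delta$ with a fiber gives
$\deg_f\Delta\le 2$.

Contract $X$ over $K$ to a relatively minimal conic bundle. A singular fiber
of such a bundle consists of two conjugate lines, which is incompatible
with the existence of a section. So the result is a Hirzebruch surface. The
proper transform of a minimal section is a section $\sigma$ of $f$ with
$\sigma^2\le 0$.

Write $\Delta=\epsilon\sigma+\Delta'$, where $0\le\epsilon<1$ and $\sigma$
is not a component of $\Delta'$. By adjunction,
$$0\ge (K_X+\Delta)\cdot\sigma
=-2-(1-\epsilon)\sigma^2+\Delta'\cdot\sigma .$$
Hence $\deg\Delta_\sigma\le\Delta'\cdot\sigma\le 2$, and Theorems
\ref{theo:line} and \ref{theo:fib} apply. Finally, every smooth rational
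surface over $\oK$ other than $\bP^2$ has a birational morphism to a
Hirzebruch surface, and hence a ruling.
\hfill $\square$

\begin{exam}
Let $D\subset\bP^1\times\bP^1$ be a smooth curve of type $(4,2e)$,
$e\ge 1$, with weight two. The orbifold is Calabi--Yau for $e=2$ and has
Kodaira dimension one for $e>2$. There is no vertical boundary for the
ruling on whose fibers $D$ has degree four. So Theorem \ref{theo:fib} gives
weak approximation over $K$ for every $e$. The double cover branched along
$D$ is an elliptic K3 surface for $e=2$, and has Kodaira dimension one for
$e>2$. For $e=2$, potential density also follows from \cite{BT}. Our
argument needs no rational points on the cover.
\end{exam}

\subsection{Potential density}

The base of a ruling may have genus one. Also, $\Delta_\sigma$ may have
large degree even though the orbifold base (\ref{eqn:base}) is special.
Conjecture \ref{conj:campana} holds in these cases too.

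\begin{theo}\label{theo:special}
Let $(X,\Delta)$ be an orbifold surface. Suppose that over $\oK$ it has a
ruling $f:X\ra B$ with
$$\deg_f\Delta\le 2\qquad\text{and}\qquad\deg(K_B+\Delta_B)\le 0 .$$
Then its Campana points are potentially dense.
\end{theo}

{\em Proof.}
We work first over $\oK$. There is a finite cover $\nu:B'\ra B$, with $B'$
of genus at most one, whose ramification indices above each $b$ are
divisible by $m_b$. If $B$ has genus one, then $\Delta_B=0$ and we take
$B'=B$. Otherwise we use Section \ref{sect:covers}.

The lifts $B'\ra X$ of $\nu$ are the points of a projective line over
$\oK(B')$. By weak approximation, we may prescribe the values of a lift at
finitely many points, as long as each value is attained by a formal local
lift.

Let $\Sigma\subset B'$ be the finite set of points $b'$ for which
$f^{-1}(\nu(b'))$ contains a component of $D$. For $b'\in\Sigma$, put
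$b=\nu(b')$ and let $e$ be the ramification index. Choose $\Gamma$ with
$a_\Gamma m_\Gamma=m_b$, and a general point $x\in\Gamma$. In suitable formal
coordinates $(u_1,u_2)$ at $x$ and $s$ at $b'$, we have $f=u_1^{a_\Gamma}$
and $\nu=s^e$. So $(u_1,u_2)=(s^{e/a_\Gamma},0)$ is a local lift. Any lift
sending $b'$ to $x$ meets $\Gamma$ there with multiplicity $e/a_\Gamma$,
which is divisible by $m_\Gamma$. It meets no other component of $D$ at $b'$.

Let $\sigma_1$ be a lift, not contained in $D$, with these values on
$\Sigma$. Put $\Sigma_1=\sigma_1^{-1}(D)\setminus\Sigma$. Every fiber of $f$
has a component of multiplicity one. So there is a second lift $\sigma_2$,
not contained in $D$, with the same values on $\Sigma$ and with
$\sigma_2(\Sigma_1)\cap D=\emptyset$. Put
$\Sigma_2=\sigma_2^{-1}(D)\setminus\Sigma$. The two open sets
$B'\setminus\Sigma_j$ cover $B'$. On $B'\setminus\Sigma_j$, each
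$\sigma_j^*D_\alpha$ is $m_\alpha$ times an effective divisor.

Extend $K$ so that all these objects are defined over $K$ and $B'(K)$ is
infinite. Choose $S$ so that the last two assertions hold on models over
$\cO_S$. Let $b'\in B'(K)$ lie outside $\Sigma\cup\Sigma_1\cup\Sigma_2$.
Then for every $v\notin S$, one of the points $\sigma_1(b')$,
$\sigma_2(b')$ is Campana at $v$. For all but finitely many $b'$, the fiber
$f^{-1}(\nu(b'))$ therefore satisfies the hypotheses of Proposition
\ref{prop:curve}, with $T=S$ and $Z=\emptyset$. So infinitely many fibers
contain infinitely many Campana points.
\hfill $\square$

\begin{coro}
Let $(X,\Delta)$ be a special orbifold surface with simple normal crossings
boundary. Conjecture \ref{conj:campana} holds in each of the following cases:

a) $\kappa(K_X+\Delta)=1$, and $D$ meets the general fiber of the Iitaka
fibration;

b) $\kappa(K_X+\Delta)=-\infty$, and some minimal model program for
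$K_X+\Delta$ over $\oK$ ends with a fibration over a curve.
\end{coro}

{\em Proof.}
In case a), abundance for log surfaces shows that the Iitaka fibration is a
morphism whose general fiber $C$ has $(K_X+\Delta)\cdot C=0$. As
$\Delta\cdot C>0$, the curve $C$ is rational and $\Delta\cdot C=2$. In case
b), the induced fibration of $X$ has $(K_X+\Delta)\cdot C<0$. In both cases
the fibration is a ruling, by Tsen's theorem, and
$\deg(K_B+\Delta_B)\le 0$ because the orbifold is special.
\hfill $\square$

\

Our method does not settle the following cases of Conjecture
\ref{conj:campana} and Problem \ref{prob:wa}.

\begin{enumerate}
\item Orbifold structures on $\bP^2$ with $2<\deg\Delta\le 3$. The basic
examples are smooth quintics and sextics of weight two.
\item Genus one fibrations with vertical boundary. These include the
problem of potential density for elliptic surfaces.
\item Orbifolds with infinite weights. For the weights $(2,2,\infty)$ the
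cover is a torus, and the compactness used in Proposition
\ref{prop:return} may fail.
\end{enumerate}

\end{document}
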